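\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\carac}{char}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sp}{\mathsf{S}}
\newcommand{\Sr}{\widetilde{\mathsf{S}}}
\newcommand{\Mo}{\mathsf{M}}
\newcommand{\un}{\mathbf{1}}

\newtheorem{itheorem}{Theorem}[section]
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

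\begin{document}
\begin{abstract}
Serre asked whether a finite $l$-group acting on an affine space over a field $k$ of characteristic not $l$ must fix a rational point. We determine the answer for two classes of fields:

--- For a $p$-adic field with residue field $\Ff_q$, it is positive exactly when $l$ divides $q-1$.

--- For a finitely generated field, it is positive exactly when the field is finite.

We also prove that over any perfect field, and in any dimension, the fixed locus supports a zero-cycle of degree one.
\end{abstract}
\title[Rational fixed points over local and finitely generated fields]{Rational fixed points on the affine space over local and finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In \cite{Ser} Serre raised the following question.\\

\emph{Given a field $k$ and a prime number $l\neq\carac k$, does every action of a finite $l$-group on the affine space $\Aa^n$ over $k$ have a $k$-rational fixed point?}\\

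Let us say that $k$ has the \emph{fixed point property at $l$} if the answer is positive for all $n$. This property has been established for the fields below.
\begin{itemize}
\item Finite fields and algebraically closed fields \cite{Ser}.
\item Separably closed fields and the real numbers \cite{EN}.
\item Henselian discretely valued fields of characteristic zero, whose residue field is algebraically closed of characteristic not $l$, or is $\Ff_q$ with $l\mid q-1$ \cite{EN}.
\item Pseudo algebraically closed fields, and $a$-special fields for a prime $a\neq\carac k$, that is, fields whose finite extensions all have degree a power of $a$ \cite{Hau}.
\end{itemize}
The answer is also positive when $n\leq 2$ \cite{EN}, and when $n=3$ and $k$ is perfect and fertile \cite{Hau}.

The condition $l\mid q-1$ of Esnault and Nicaise comes from their method, which counts points modulo $q-1$. We show that it is necessary, and that Serre's theorem on finite fields extends to no other finitely generated field.

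\begin{itheorem}
\label{th:1}
Let $k$ be a field and $l\neq\carac k$ a prime number.
\begin{enumerate}[(i)]
\item Assume that $k$ is a henselian discretely valued field of characteristic zero with residue field $\Ff_q$. Then $k$ has the fixed point property at $l$ if and only if $l\mid q-1$.
\item Assume that $k$ is finitely generated. Then $k$ has the fixed point property at $l$ if and only if $k$ is finite.
\end{enumerate}
\end{itheorem}

For instance, all involutions of affine spaces over $\Qq_p$ have a rational fixed point if and only if $p\neq2$. The ``if'' parts are the results recalled above. The ``only if'' parts follow from a more general statement, which also applies to fields of cohomological dimension one such as $\overline{\Ff}_p(t)$.

\begin{itheorem}
\label{th:2}
Let $k$ be a field and $l\neq\carac k$ a prime number. Assume that one of the following conditions holds.
\begin{enumerate}[(i)]
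\item $k$ has a discrete valuation with residue field $\Ff_q$, where $l\nmid q-1$.
\item $k$ has positive characteristic, and is finitely generated of transcendence degree at least one over some subfield.
\item $k$ is finitely generated of transcendence degree at least two over some subfield.
\end{enumerate}
Then every finite group of order divisible by $l$ acts on some affine space over $k$ without rational fixed point.
\end{itheorem}

Haution \cite[Theorem~1.1]{Hau} considered zero-cycles in place of rational points. For $l$-groups and for cyclic groups of order prime to the characteristic exponent $p$, he found on the fixed locus a zero-cycle whose degree is a power of $p$, and one of degree one when $k$ is perfect and $n\leq4$. The bound on $n$ is imposed by resolution of singularities. We remove it.

\begin{itheorem}
\label{th:3}
Let $k$ be a perfect field. Let $G$ be a finite group of order invertible in $k$, having a normal subgroup of prime power order with cyclic quotient. Then for every $n$ and every action of $G$ on $\Aa^n$, the fixed locus supports a zero-cycle of degree one.
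\end{itheorem}

Some cases remain undecided here. We do not know whether $\mathbb{C}(t)$ has the fixed point property, nor whether $\Ff_q(\!(t)\!)$ has it when $l\mid q-1$, nor whether Theorem~\ref{th:3} holds over imperfect fields. Our proof of Theorem~\ref{th:2} gives no explicit dimension.\\

To prove Theorem~\ref{th:2} we construct a variety without rational point whose reduced motivic spectrum is torsion prime to $l$. We dominate it by the fixed locus of an action on a contractible variety, and then replace that variety by an affine space. The last step uses a torus $T$ such that $T(k)$ has no $l$-torsion and is not $l$-divisible; this is where the condition $l\nmid q-1$ enters.

The model for the construction is the converse to Smith theory of Jones \cite{Jon} and Oliver \cite{Oli} in topology. Cells are replaced by affine modifications \cite{KZ}. Their invariance up to stable isomorphism goes back to Asanuma \cite{Asa}, and their relation to suspensions is studied in \cite{ADO}. To turn motivic homotopy classes into morphisms of varieties, we combine the affine representability theory of Asok, Hoyois and Wendt \cite{AHW1,AHW2} with the patching methods of Quillen, Suslin and Vorst \cite{Qui,Sus,Vor}. Theorem~\ref{th:3} is independent of all this. It rests on Temkin's inseparable local uniformisation and on the characteristic cycle of Beilinson and T.~Saito.

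Conventions and quoted results are collected in \S\ref{sect:notation}. We prove Theorem~\ref{th:3} in \S\ref{sect:cycles}. The construction of actions occupies \S\ref{sect:modif}--\S\ref{sect:actions}, and Theorems~\ref{th:1} and~\ref{th:2} are deduced in \S\ref{sect:fields}.

\section{Notation}
\label{sect:notation}
\emph{Throughout, $k$ is the base field and $l\neq\carac k$ is a prime number.}

\subsection{Varieties}
A variety is a reduced separated $k$-scheme of finite type. Its index $n_X$ is the g.c.d.\ of the degrees of its closed points, and $\chi(X)$ is its $l$-adic Euler characteristic with compact supports. Vector spaces and vector bundles are identified with the associated schemes. An affine bundle is a torsor under a vector bundle; over an affine base it has a section. Two $B$-schemes $X,X'$ are \emph{stably isomorphic over $B$} if $X\times\Aa^i\simeq X'\times\Aa^j$ over $B$ for some $i,j$. When $B=\Spec k$ we write $X\approx X'$.

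\subsection{Group actions}
In \S\ref{sect:modif}--\S\ref{sect:fields}, our constructions involve finite \'etale group schemes of order invertible in $k$. They are linearly reductive. Thus on an affine variety, an equivariant morphism from an invariant closed subscheme to a representation extends equivariantly, and an invariant ideal is generated by the components of an equivariant morphism to a representation. The fixed scheme of an action on a smooth variety is smooth.

\subsection{Motivic spectra}
Let $\SH(k)$ be the stable motivic homotopy category, with unit $\un$. We write $N\{r\}=N\wedge(\Pp^1)^{\wedge r}$. For a smooth variety $X$ we let $\Sp(X)=\Sigma^\infty X_+$, and $\Sr(X)$ is the fibre of $\Sp(X)\to\un$. We call $X$ \emph{contractible} if $\Sr(X)=0$. We use the following results.
\begin{enumerate}
\item[(M1)] For a smooth closed subvariety $D$ of a smooth variety $B$, the quotient $B/(B-D)$ is the Thom space of the normal bundle, naturally for transverse morphisms. A morphism of motivic spaces over $B$ is an equivalence if it is one over a closed subscheme and over its complement \cite[\S3, Theorems~2.23 and~2.21]{MV}.
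\item[(M2)] The objects $\Sp(X)$ are compact. For pointed smooth varieties $X',X$, the group of morphisms $\Sr(X')\to\Sr(X)$ is the colimit over $r$ of the sets of pointed unstable homotopy classes $(\Pp^1)^{\wedge r}\wedge X'\to(\Pp^1)^{\wedge r}\wedge X$ \cite[\S5]{Voe}.
\item[(M3)] The endomorphism ring of $\un$ is the Grothendieck--Witt ring $\GW(k)$ (\cite{Mor}, \cite[Theorem~10.12]{BH}). For a finite separable extension $L/k$, the transfer $\un\to\Sp(\Spec L)$ followed by the projection is the trace form \cite{Hoy}. Recall that if $k$ is not formally real, the elements of rank zero in $\GW(k)$ are nilpotent.
\item[(M4)] If $k$ is perfect of finite $2$-cohomological dimension, a compact object of $\SH(k)$ whose motive vanishes is zero \cite[Conservativity Theorem~I]{Bac}.
\item[(M5)] If $\carac k=p>0$, extension of scalars to the perfect closure is an equivalence on $\SH[1/p]$ \cite{EK}.
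\end{enumerate}

\section{Zero-cycles of degree one}
\label{sect:cycles}
\emph{In this section the field $k$ is perfect.}

\subsection{Euler characteristic and index}
\begin{lemma}
\label{lemm:model}
Every smooth irreducible variety $X$ is birational to a projective variety $X'$ such that $n_X\mid n_{X'}$.
\end{lemma}
\begin{proof}
Let $v$ be a valuation of $K=k(X)$, trivial on $k$. By \cite[Theorem~1.3.2]{Tem}, there are an affine model $X_v$ of $K$ and a finite purely inseparable extension $L/K$ such that the extension of $v$ to $L$ is centred at a smooth point of the normalisation $Y_v$ of $X_v$ in $L$. We may assume that $X_v$ is normal. Then $Y_v\to X_v$ is a universal homeomorphism, and shrinking $X_v$ we may assume that $Y_v$ is smooth. As $k$ is perfect, corresponding closed points of $X_v$ and $Y_v$ have the same degree. The index of a smooth irreducible variety equals that of any dense open subvariety \cite[Proposition~6.8]{GLL}. Applying this to $X$ and to $Y_v$, we obtain $n_{X_v}=n_X$.

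The Riemann--Zariski space of $K/k$ is quasi-compact, so there are finitely many $X_v$ such that every valuation has a centre on one of them. Let $X'$ be a projective model of $K$ dominating a projective closure of each. A closed point of $X'$ is the centre of some valuation, hence maps into one of these $X_v$. Its degree is therefore divisible by $n_X$.
\end{proof}

The next statement is proved in \cite[\S3.1]{Hau} when $\carac k=0$ or $\dim X\leq3$.

\begin{proposition}
\label{prop:chi}
Every variety $X$ supports a zero-cycle of degree $\chi(X)$.
\end{proposition}
\begin{proof}
By additivity of $\chi$ and noetherian induction, we may replace $X$ by any non-empty open subvariety. So we may assume that $X$ is smooth, irreducible, and open in a variety $X'\subset\Pp^N$ as in Lemma~\ref{lemm:model}. Let $j\colon X\to\Pp^N$ be the immersion. The characteristic cycle of $j_!\Ff_l$ is a cycle of dimension $N$ on the cotangent bundle of $\Pp^N$, defined over $k$ and supported above $X'$. Its coefficients are integers \cite[Theorem~5.18]{Sai}, and its intersection with the zero-section has degree $\chi(X)$ \cite[Theorem~7.13]{Sai}. This intersection is the class of a zero-cycle on $X'$. Thus $n_X\mid n_{X'}\mid\chi(X)$.
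\end{proof}

\subsection{Fixed loci}
\begin{proof}[Proof of Theorem~\ref{th:3}]
Let $G_0$ be the given normal subgroup, which we may assume to be an $l$-group, and let $g$ generate $G/G_0$. By Smith theory, $S=(\Aa^n)^{G_0}$ is smooth and geometrically connected, and its $\Qq_l$-cohomology with compact supports is concentrated in top degree \cite[\S3.2]{Hau}. So the alternating trace of $g$ on this cohomology is $1$. By \cite[Theorem~3.2]{DL} the trace equals $\chi(S^g)$, and we apply Proposition~\ref{prop:chi} to $S^g=(\Aa^n)^G$.
\end{proof}

\begin{corollary}
Every form of $\Aa^n$ over $k$ supports a zero-cycle of degree one. If $k$ is $a$-special for a prime $a$, possibly equal to $\carac k$, then these forms and the fixed loci of Theorem~\ref{th:3} have rational points.
\end{corollary}
\begin{proof}
A form of $\Aa^n$ has Euler characteristic $1$. Over an $a$-special field, a variety of index one has a rational point.
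\end{proof}

\section{Affine modifications}
\label{sect:modif}

\subsection{Presentations}
\begin{definition}
Let $C\to D$ be a morphism of smooth affine varieties. A \emph{presentation} of $C$ over $D$ is a morphism $H\colon D\times E\to E'$, where $E,E'$ are vector spaces, which is smooth along $H^{-1}(0)$, together with a $D$-isomorphism $C\simeq H^{-1}(0)$. A \emph{complete intersection} is a variety with a presentation $F\colon E\to E'$ over $\Spec k$. Adding a variable and an equation, we always arrange that $E'\neq0$.
\end{definition}

The tangent bundle of a complete intersection is stably trivial. The following lemma is standard.

\begin{lemma}
\label{lemm:presentation}
Let $C\to D$ be an equivariant morphism of smooth affine varieties. Then some equivariant vector bundle $C'\to C$ has an equivariant presentation over $D$. If $C$ and $D$ have stably trivial tangent bundles, then $C'\to C$ is stably trivial (ignoring the actions).
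\end{lemma}
\begin{proof}
Embed $C$ equivariantly in $D\times E_1$ over $D$, and let $C'$ be the normal bundle. Write $C'$ as a direct summand of $C\times E_2$, for a representation $E_2$. The normal bundle of $C'$ in $D\times E_1\times E_2$ is then $C'\times E_2$. So the ideal $I$ of $C'$ is generated modulo $I^2$ by an equivariant morphism $h$ to $E_2$. By Nakayama's lemma, $C'$ is open and closed in the scheme $h^{-1}(0)$. Let $e$ be an invariant function equal to $0$ on $C'$ and to $1$ on the rest of $h^{-1}(0)$. With one more variable $s$, the pair $(h,e+(1-e)s)$ is a presentation of $C'$.
\end{proof}

\subsection{The construction}
Let $B$ be a smooth affine variety, and $S$ a closed subscheme whose ideal is generated by the components of $g\colon B\to V$. To a morphism $H\colon B\times E\to E'$ we attach the $B$-scheme
\begin{equation}
\label{eq:modif}
\{(b,x,U)\in B\times E\times\Hom(V,E')\ :\ H(b,x)=Ug(b)\}.
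\end{equation}
It is an affine bundle over $B-S$. We use it in two cases.
\begin{itemize}
\item If $S=D$ is smooth and $H|_{D\times E}$ presents $C$ over $D$, we denote it by $B[C\to D]$. The preimage of $D$ is $C\times\Hom(V,E')$.
\item If $S$ is arbitrary and $H=F\colon E\to E'$ presents a complete intersection $X$, we denote it by $B\langle S,X\rangle$.
\end{itemize}
We write $\Sigma_VX=V\langle0,X\rangle$, using $g=\mathrm{id}$, and $\Sigma_rX$ when $V=\Aa^r$. Thus $\Sigma_r\Sigma_sX=\Sigma_{r+s}X$. In the presence of a group action, we choose $g$ and $H$ equivariant.

Where $g=0$, the differential of $H-Ug$ is already surjective along $D\times E$ in the first case, and along $E$ in the second. Hence $B[C\to D]$ is smooth and transverse to $D$, and $B\langle S,X\rangle$ is smooth over $B$. Both are complete intersections if $B$ is.

\begin{lemma}
\label{lemm:type}
\begin{enumerate}[(i)]
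\item If $B$ and $D$ are complete intersections and $D$ has codimension $c$ in $B$, the fibre of $\Sp(B[C\to D])\to\Sp(B)$ is the fibre of $\Sp(C)\{c\}\to\Sp(D)\{c\}$.
\item The fibre of $\Sp(B\langle S,X\rangle)\to\Sp(B)$ is $B/(B-S)\wedge\Sr(X)$, naturally in $(B,g)$. In particular $\Sr(\Sigma_rX)\simeq\Sr(X)\{r\}$.
\item If $X$ has a rational point, the motivic space $\Sigma_1X$ is equivalent to $\Pp^1\wedge X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Affine bundles are equivalences, and in (i) the normal bundle of $D$ is stably trivial. So (i) follows from purity (M1). Setting $U=0$ defines a morphism $B\times X\to B\langle S,X\rangle$, which over $S$ is the zero-section of a vector bundle. By (M1), the space $B\langle S,X\rangle$ is thus the homotopy pushout of
\[
B-S\leftarrow(B-S)\times X\to B\times X.
\]
This gives (ii). It also identifies $\Sigma_1X$ with the join of $\Gm$ and $X$, whence (iii).
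\end{proof}

\subsection{Stable isomorphisms}
\begin{lemma}
\label{lemm:shear}
Let $B$ be an affine scheme, and $(u,p_i)\colon S\to B\times E_i$ closed immersions, for $i=0,1$. Then a $B$-automorphism of $B\times E_0\times E_1$ carries $(u,p_0,0)$ to $(u,0,p_1)$. It may be lifted to any affine scheme containing $B$ as a closed subscheme.
\end{lemma}
\begin{proof}
Extend $p_1$ to $B\times E_0$ and add it to the last coordinate. Then extend $p_0$ to $B\times E_1$ and subtract it from the middle coordinate. Both operations lift.
\end{proof}

In particular, two closed immersions of a scheme in an affine space become conjugate after adding enough zero coordinates.

\begin{lemma}
\label{lemm:stable}
The following hold up to stable isomorphism over $B$.
\begin{enumerate}[(i)]
\item The scheme \eqref{eq:modif} depends only on $S$ and $H|_{S\times E}$.
\item If the ideal of $D$ is generated by a regular sequence, then $B[C\to D]$ depends only on the stable isomorphism class of $C$ over $D$. For any $S$, the variety $B\langle S,X\rangle$ depends only on $S$ and the stable isomorphism class of $X$.
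\item If $S_0$ and $S_1$ are disjoint, then $B\langle S_0\sqcup S_1,X\rangle$ is $B\langle S_0,X\rangle\times_BB\langle S_1,X\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): Replacing $g$ by $(g,0)$ multiplies the scheme by an affine space. If $g'$ generates the same ideal, then $(g,0)$ and $(0,g')$ differ by an invertible matrix, which is absorbed in $U$. Changing $H$ modulo $g$ amounts to a translation of $U$.

(ii): Let $g_r,\dots,g_1$ be the regular sequence. Put $B_i=\{g_{i+1}=\dots=g_r=0\}$ and
\[
C_i=\{H=g_1U_1+\dots+g_iU_i\}\subset B_i\times E\times(E')^i,
\]
so that $C_0=C$ and $C_r=B[C\to D]$. The function $g_i$ is a nonzerodivisor on $C_i$: outside $D$ because $C_i\to B_i$ is flat there, and above $D$ by transversality. Hence $\Oc(C_i)=R[I/g_i]$, where $R=\Oc(B_i\times E\times(E')^{i-1})$ and $I\subset R$ is the ideal of $C_{i-1}$. If we replace $R$ by $R[s]$, and $I$ by $I[s]$ or by $(I,s)$, this algebra acquires one free variable. By Lemma~\ref{lemm:shear}, the stable class of $C_i$ over $B_i$ therefore depends only on that of $C_{i-1}$ over $B_{i-1}$. This proves the first statement. The second follows, since $B\langle S,X\rangle$ is the pull-back of $\Sigma_VX$ along $g$.

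(iii): The fibre product has equations $F(x)=Ug_0$ and $F(x')=U'g_1$. Let $e$ be a function equal to $1$ on $S_0$ and to $0$ on $S_1$, and use the coordinates $z=ex+(1-e)x'$ and $x-x'$. After translating $U$ and $U'$, the equations become $F(z)=Ug_0=U'g_1$. The rows of $(U,U')$ lie in the module $\{(u,u'):ug_0=u'g_1\}$. This module is stably free because $(g_0,g_1)$ is unimodular, and $(u,u')\mapsto ug_0$ maps it onto the ideal of $S_0\sqcup S_1$. After adding free variables we may choose a basis, and we obtain the equation of $B\langle S_0\sqcup S_1,X\rangle$.
\end{proof}

Note that the ideal of a complete intersection in its ambient affine space can be generated by a regular sequence, since its height equals its number of generators.

\section{Morphisms to a suspension}
\emph{In this section the field $k$ is infinite.} We fix a complete intersection $X$, presented by $F\colon\Aa^n\to\Aa^m$, and an integer $r\geq m+2$. We put
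\[
Y=\Sigma_rX=\{F(x)=t_1U_1+\dots+t_rU_r\},
\]
and let $y_0$ be the point given by $x=0$, $t=(1,0,\dots,0)$, $U=(F(0),0,\dots,0)$.

\subsection{A group of automorphisms}
By a \emph{family} we mean an automorphism $\phi$ of $Y\times\Aa^N\times\Aa^1$ over $\Aa^N\times\Aa^1$, for some $N$, which is the identity over $\Aa^N\times0$. Let $\mu$ be the last coordinate. For a $k$-algebra $R$ and $a\in R^N$, we obtain an automorphism $\phi_a$ of $Y_{R[\mu]}$. As $\phi$ and $a$ vary, these form a group $\Ec(R)$, which acts on $Y(R)$ by setting $\mu=1$. We write $y\sim y'$ for points in the same orbit. Replacing $\mu$ by $c\mu$, where $c$ is a new parameter, transforms a family into a family. Hence $\Ec$ commutes with finite products, and its identity is $\Aa^1$-homotopic to the constant map.

\begin{lemma}
\label{lemm:patch}
\begin{enumerate}[(i)]
\item Let $R\to R'$ be a homomorphism and $h\in R$, with $R\to R'/h$ surjective. Then every element of $\Ec(R'_h)$ is a product $e'e$, where $e'$ comes from $\Ec(R')$ and $e$ from $\Ec(R_h)$.
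\item Let $R$ be a domain and $y\in Y(R[\lambda])$. If $y\sim y(0)$ over $R_{\mathfrak m}[\lambda]$ for all maximal ideals $\mathfrak m$, then $y\sim y(0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi$ be a family, and view $h,a,b$ as variables. The automorphism $\phi_{a/h+b}\,\phi_{a/h}^{-1}$ is the identity for $b=0$. Substituting $h^sb$ for $b$, with $s$ large, clears its denominators and those of its inverse. So there is a family $\psi$ such that
\[
\psi_{h,a,b}=\phi_{a/h+h^sb}\,\phi_{a/h}^{-1}\quad\text{when $h$ is invertible.}
\]

(i): Replacing $h$ by a power, write the element as $\phi_{a'/h}$ with $a'\in(R')^N$. We have $a'=a+h^{s+1}b$ with $a\in R^N$ and $b\in(R')^N$. Then $\phi_{a'/h}=\psi_{h,a,b}\,\phi_{a/h}$.

(ii): The elements $c\in R$ such that $y(\lambda+c\xi)\sim y(\lambda)$ over $R[\lambda,\xi]$ form an ideal $J$. Given $\mathfrak m$, write $y(\lambda)=\phi_{a(\lambda)/h}\,y(0)$ with $h\notin\mathfrak m$. Define $b$ by $a(\lambda+h^{s+1}\xi)=a(\lambda)+h^{s+1}b$. Then $y(\lambda+h^{s+1}\xi)=\psi_{h,a(\lambda),b}\,y(\lambda)$, so that $h^{s+1}\in J$. Thus $1\in J$, and we set $\lambda=0$.
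\end{proof}

\begin{lemma}
\label{lemm:field}
If $K/k$ is a field extension and $y\in Y(K[\lambda_1,\dots,\lambda_d])$, then $y\sim y_0$.
\end{lemma}
\begin{proof}
The following moves, with parameters $c\in\Aa^1$, $w\in\Aa^n$, $z\in\Aa^m$ and indices $i\neq j$, become families once the parameter is multiplied by $\mu$.
\begin{enumerate}[(a)]
\item $t_i\mapsto t_i+ct_j$ and $U_j\mapsto U_j-cU_i$.
\item $x\mapsto x+t_iw$ and $U_i\mapsto U_i+(F(x+t_iw)-F(x))/t_i$.
\item $U_i\mapsto U_i+t_jz$ and $U_j\mapsto U_j-t_iz$.
\item $t\mapsto t+c\,\kappa(U)$, where $\kappa(U)\in\ker U$ has as entries in positions $2,\dots,m+2$ the signed maximal minors of $(U_2,\dots,U_{m+2})$, and zeros elsewhere.
\end{enumerate}
We make two observations. First, over any ring, a point at which $t_1,t_2$ generate the unit ideal is equivalent to $y_0$. Indeed, as $r\geq3$ we reach $t=(1,0,\dots,0)$ by (a), then $x=0$ by (b), and $U_2=\dots=U_r=0$ by (c).

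Second, at a point over a field with $t_1=0$, we can achieve $t_2\neq0$ by moves which fix the function $t_1$. If $t\neq0$ we use (a). If $t=0$, then $dF_x$ is surjective and (b) adds $dF_x(w)$ to $U_i$. So we can achieve $\kappa(U)\neq0$, and then $t\neq0$ by (d).

This settles the case $d=0$. For $d>0$ we may therefore assume that $t_1\neq0$. After a linear change of variables, $t_1$ is a scalar multiple of a monic polynomial in $\lambda_d$. By induction on $d$ and Lemma~\ref{lemm:patch}(ii), it suffices to show that $y\sim y_0$ over $R[\lambda_d]$, for each local ring $R$ of $K[\lambda_1,\dots,\lambda_{d-1}]$. Only finitely many maximal ideals of $R[\lambda_d]$ contain $t_1$. We apply the second observation at each of them in turn, lifting the parameters so that they vanish at the others. Then the first observation applies.
\end{proof}

\begin{proposition}
\label{prop:invariance}
If $R$ is a smooth $k$-algebra, then $y\sim y(0)$ for all $y\in Y(R[\lambda_1,\dots,\lambda_d])$.
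\end{proposition}
\begin{proof}
By Lemma~\ref{lemm:patch}(ii), applied to one variable at a time, it suffices to prove the following: if $R$ is a local ring of a smooth irreducible affine variety $W$, and $\lambda$ is any finite set of variables, then every $y\in Y(R[\lambda])$ is equivalent to $y_0$. We use induction on $\dim W$.

By Lemma~\ref{lemm:field}, after shrinking $W$, the point $y$ is defined over $\Oc(W)[\lambda]$ and is equivalent to $y_0$ outside a reduced divisor $Z\subset W$. We may assume that $Z$ contains the closed point of $\Spec R$. Gabber's presentation lemma \cite[Theorem~3.1.1]{CTHK} provides a local ring $A$ of $\Aa^{\dim W-1}$, a semilocalisation $R'$ of $\Oc(W)$ of which $R$ is a localisation, and an essentially \'etale homomorphism $A[s]\to R'$, with the following property. The scheme $Z\cap\Spec R'$ maps isomorphically onto a closed subscheme of $\Spec A[s]$, of which it is the preimage. As $A[s]$ is factorial, that subscheme is defined by one element $h$, and $A[s]/h=R'/h$.

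By Lemma~\ref{lemm:patch}(i) we have $y=e'e\,y_0$ over $R'_h[\lambda]$, with $e'\in\Ec(R'[\lambda])$ and $e\in\Ec(A[s]_h[\lambda])$. Since $A[s]=R'\times_{R'_h}A[s]_h$, the points $e'^{-1}y$ and $e\,y_0$ glue to a point of $Y(A[s,\lambda])$. By induction it is equivalent to $y_0$, and hence so is $y$.
\end{proof}

\subsection{Homotopy classes}
\begin{theorem}
\label{th:naive}
For every smooth $k$-algebra $R$, the set of unstable motivic homotopy classes $\Spec R\to Y$ is $Y(R)/\Ec(R)$.
\end{theorem}
\begin{proof}
Let $Y_\bullet(R)$ and $\Ec_\bullet(R)$ be the values of $Y$ and $\Ec$ on the algebraic simplices over $R$. The simplicial group $\Ec_\bullet(R)$ is contractible. By Proposition~\ref{prop:invariance} the quotient $Y_\bullet(R)/\Ec_\bullet(R)$ is constant. So $Y_\bullet(R)$ is a disjoint union of homogeneous spaces, hence a Kan complex, and its set of components is $Y(R)/\Ec(R)$.

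By \cite[Remark~2.1.2 and Proposition~2.1.3]{AHW2}, it suffices to check affine Nisnevich excision in the sense of \cite[\S2.1]{AHW1}. This means that if $R\to R'$ is \'etale and $R/h=R'/h$, then $Y_\bullet(R)$ is the homotopy fibre product of $Y_\bullet(R_h)$ and $Y_\bullet(R')$ over $Y_\bullet(R'_h)$. It is certainly their strict fibre product.

Consider a map equivariant under a simplicial group, whose target is a disjoint union of homogeneous spaces. It is a fibre bundle, hence a Kan fibration if its fibres are Kan complexes. This applies to the map
\[
\Ec_\bullet(R'_h)\times Y_\bullet(R'_h)\to Y_\bullet(R'_h)^2,\qquad(e,y)\mapsto(y,ey)
\]
and the group $\Ec_\bullet(R'_h)^2$, since the non-empty fibres are torsors under stabilisers. The source is thus a path object, and the homotopy fibre product is
\[
P=\{(y,y',e)\in Y_\bullet(R_h)\times Y_\bullet(R')\times\Ec_\bullet(R'_h)\ :\ ey=y'\}.
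\]
The projection $P\to\Ec_\bullet(R'_h)$ is equivariant under $\Ec_\bullet(R_h)\times\Ec_\bullet(R')$, which is transitive on the target by Lemma~\ref{lemm:patch}(i). Its fibre over $1$ is $Y_\bullet(R)$. So it is a Kan fibration with contractible base, and $Y_\bullet(R)\to P$ is a weak equivalence.
\end{proof}

\begin{corollary}
\label{cor:naive}
\begin{enumerate}[(i)]
\item Let $X'$ be a complete intersection and $f\colon\Sr(X')\to\Sr(X)$ a morphism. For all large $r$, there is a morphism of varieties $\Sigma_rX'\to\Sigma_rX$ inducing $f\{r\}$, up to isomorphisms of the source and the target.
\item Assume that $X$ is contractible and that $r$ is large. Then any two closed immersions of a scheme $S$ in $Y\times\Aa^j$ become conjugate under an automorphism of $Y\times\Aa^{j+N}$, after adding a large enough number $N$ of zero coordinates.
\end{enumerate}
\end{corollary}
\begin{proof}
The varieties $\Sigma_1X$ and $\Sigma_1X'$ have rational points. So (i) follows from (M2), Lemma~\ref{lemm:type}(iii) and Theorem~\ref{th:naive}.

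In (ii), the same results show that $\mathrm{id}_Y\sim y_0$. Thus there are a family $\phi$ and a morphism $a$ from $Y$ to its parameter space such that $y=\phi_{a(y)}y_0$. Fix a closed immersion $\iota$ of $S$ in an affine space. By Lemma~\ref{lemm:shear}, a closed immersion with first component $u\colon S\to Y$ becomes conjugate to $(u,a\circ u,\iota)$. The automorphism $(y,b,z)\mapsto(\phi_b^{-1}y,b,z)$ carries this to $(y_0,a\circ u,\iota)$, which is conjugate to $(y_0,0,\iota)$.
\end{proof}

\section{Construction of actions}
\label{sect:actions}
\emph{In this section the field $k$ is infinite and not formally real.} We let $G=\Zz/l$, and $\rho$ is its reduced regular representation, so that $\rho^G=0$ and $\dim\rho=l-1$.

\subsection{From contractible varieties to the affine space}
\begin{lemma}
\label{lemm:cone}
Let $C\to D$ be a morphism with a presentation, where $C$ and $D$ are stably isomorphic to the same contractible complete intersection. Embed $D\subset\Aa^{N_0}\subset\Aa^N$. Then $\Aa^N[C\to D]\approx\Spec k$ for all large $N$.
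\end{lemma}
\begin{proof}
By Lemmas~\ref{lemm:shear} and~\ref{lemm:stable}(i), the conclusion does not depend on the embedding of $D$. It is unaffected when $C$ and $D$ are multiplied by the same affine space. So we may assume that $D\subset\Aa^{N_0}$ is presented by some $F$.

Let $H$ present $C$ over $D$. Then $(F,H)$ presents $C$ over $k$, and $H-U_2t$ presents $\Sigma_rC$ over $\Sigma_rD=\{F=U_1t\}$. If $s$ denotes the $N-N_0$ additional coordinates, the modification attached to $\Sigma_rC\to\Sigma_rD$ has equation
\[
H-U_2t=U(F-U_1t)+U's.
\]
Putting $U_3=U_2-UU_1$ turns it into $H=UF+U's+U_3t$, which defines the product of $\Aa^{N+r}[C\to D]$ with an affine space. Moreover $\Sigma_rC\approx\Sigma_rD$ by Lemma~\ref{lemm:stable}(ii). Replacing $C\to D$ by $\Sigma_rC\to\Sigma_rD$, we may thus assume that $D$ has the property of $Y$ in Corollary~\ref{cor:naive}(ii).

Multiplying $C$ by an affine space, we may assume that $C\simeq D\times\Aa^j$ as $k$-varieties. The presentation embeds $C$ in some $D\times E$. After enlarging $E$, an automorphism of $D\times E$ carries $C$ onto $D\times E_0$, for a linear subspace $E_0$. By Lemma~\ref{lemm:shear} it extends to $\Aa^N\times E$ when $N$ is large. Lemma~\ref{lemm:stable} then gives
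\[
\Aa^N[C\to D]\approx(\Aa^N\times E)[C\to D\times E]\approx(\Aa^N\times E)[D\times E_0\to D\times E].
\]
For the presentation given by $E\to E/E_0$, the last variety is an affine space.
\end{proof}

\begin{lemma}
\label{lemm:embed}
Let $D\to P$ be an equivariant morphism of smooth affine $G$-varieties, inducing a closed immersion $D^G\to P^G$. Then it lifts to an equivariant closed immersion $D\to P\times\rho^j$, for some $j$.
\end{lemma}
\begin{proof}
Let $\Oc^+\subset\Oc(D)$ be the sum of the non-trivial isotypic components. The ideal of $D^G$ is generated by $\Oc^+$, hence equals $\Oc^++\Oc^+\Oc^+$. So $\Oc(D)$ is generated as an $\Oc(P)$-algebra by a finite-dimensional subrepresentation of $\Oc^+$.
\end{proof}

\begin{definition}
A smooth affine $G$-variety $D$ is \emph{realisable} if there are an equivariant vector bundle $D'\to D$, stably trivial when the action is ignored, an action of $G$ on an affine space $P$, and an equivariant morphism $D'\to P$ inducing an isomorphism $D'^G\simeq P^G$.
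\end{definition}

If $D$ is realisable and an equivariant morphism $C\to D$ induces an isomorphism of fixed loci, then $C$ is realisable, as we see by pulling back the vector bundle.

\begin{proposition}
\label{prop:exchange}
Let $C$ and $D$ be smooth affine $G$-varieties which, ignoring the actions, are stably isomorphic to the same contractible complete intersection. If $D$ is realisable and $D^G(k)\neq\varnothing$, then $C$ is realisable.
\end{proposition}
\begin{proof}
Replacing $D$ by $D'$ and using Lemma~\ref{lemm:embed}, we may assume that $D$ is closed in $P$, with $D^G=P^G$. A rational fixed point of $D$ gives a constant equivariant morphism $C\to D$. Choose $C'\to C$ and a presentation as in Lemma~\ref{lemm:presentation}. By Lemma~\ref{lemm:cone}, for large $i$ and $j$ the $G$-variety
\[
P'=(P\times\rho^j)[C'\to D\times0]\times\Aa^i
\]
is an affine space. Its fixed locus lies in the preimage of $D\times0$, which is an equivariant vector bundle over $C$, stably trivial when the action is ignored.
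\end{proof}

Let $T$ be a torus and $c\in T(k)$. We consider the finite \'etale scheme
\[
\Xi=\{z\in T:z^l=1,\ z\neq1\}\ \sqcup\ \{z\in T:z^l=c\}.
\]

\begin{proposition}
\label{prop:torus}
Let $X$ be a contractible complete intersection with a $G$-equivariant presentation. Assume that there is a morphism $\Xi\to X^G$. Then $G$ acts on an affine space in such a way that the fixed locus admits a morphism to $X^G$.
\end{proposition}
\begin{proof}
For $b\in T(k)$, let $G$ act on $T_b=\{z_1\cdots z_l=b\}\subset T^l$ by cyclic permutations. Let $\Theta$ be the disjoint union of $T_1$ and of $l-1$ copies of $T_c$. Then $\Theta^G=\{o\}\sqcup\Xi'$, where $o$ is the unit of $T_1$ and $\Xi'$ is a finite \'etale scheme mapping to $\Xi$. Since $T_b\simeq T^{l-1}$, the variety $\Theta$ is isomorphic to the free $G$-variety $\Theta'=G\times T^{l-1}$, when the actions are ignored.

Embed $\Theta$ equivariantly in $\Aa^r\times\rho^i$, with $o$ mapping to the origin. Here $\Aa^r$ has the trivial action, and we take for $r$ a multiple of $l-1$ large enough for Corollary~\ref{cor:naive}(ii) to apply to $\Sigma_rX$. Let $V$ be a large multiple of $\rho$. Let $V'$ be the multiple of $\rho$ of the same dimension as $\Aa^r\times\rho^i\times V$, and embed $\Theta'$ in $V'$ by Lemma~\ref{lemm:embed}. We now pass through four $G$-varieties, which are contractible by Lemma~\ref{lemm:type}(ii).\\

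Let $D_1=V'\langle\Theta',X\rangle$, defined using an equivariant morphism $g\colon V'\to W$. Since $0\notin\Theta'$, we may write $W=k\,g(0)\oplus W'$ as a representation. The map $(b,x,U)\mapsto(b,x,U|_{W'})$ from $D_1$ to a representation is an isomorphism above $b=0$, hence on fixed loci. So $D_1$ is realisable and has a rational fixed point.

Let $C_1=(\Aa^r\times\rho^i\times V)\langle\Theta\times0,X\rangle$. As $V$ is large, Lemmas~\ref{lemm:shear} and~\ref{lemm:stable}(i) give $C_1\approx D_1$. So $C_1$ is realisable by Proposition~\ref{prop:exchange}.

Choose a function $e$ on $\Aa^r$ with $e(0)=0$ and $e=1$ on $\Xi'$. Pulling back $C_1$ along $(t,v)\mapsto(t,0,e(t)v)$ gives
\[
D_2=(\Aa^r\times V)\big\langle(0\times V)\sqcup(\Xi'\times0),X\big\rangle.
\]
The morphism $D_2\to C_1$ is an isomorphism on fixed loci, so $D_2$ is realisable. It has a rational fixed point above any rational point of $\Aa^r-\Theta^G$.

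The preimage of $\Xi'$ under $\Sigma_rX\to\Aa^r$ is isomorphic to $\Xi'\times\Aa^j$ for some $j$. By Lemma~\ref{lemm:stable}(iii),
\[
D_2\approx(\Sigma_rX\times V)\langle\Xi'\times\Aa^j\times0,X\rangle.
\]
Let $V_0=\rho^{r/(l-1)}$, and let $\Aa^{\dim V}$ carry the trivial action. Embed $\Xi'\times\Aa^j$ in the fixed locus of $\Sigma_{V_0}X\times\Aa^{\dim V}$, using the morphism $\Xi'\to X^G\subset\Sigma_{V_0}X$ and a closed immersion in the second factor. Put
\[
C_2=(\Sigma_{V_0}X\times\Aa^{\dim V})\langle\Xi'\times\Aa^j,X\rangle.
\]
Ignoring the actions we have $\Sigma_{V_0}X=\Sigma_rX$. As $V$ is large, the two embeddings of $\Xi'\times\Aa^j$ are conjugate by Corollary~\ref{cor:naive}(ii). Thus $C_2\approx D_2$, and $C_2$ is realisable by Proposition~\ref{prop:exchange}. Since $V_0^G=0$, there are morphisms $C_2^G\to(\Sigma_{V_0}X)^G\to X^G$.
\end{proof}

\subsection{Contractible varieties with prescribed fixed locus}
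Let $M$ be a finite \'etale group scheme which is geometrically cyclic of order $\nu>1$, with $\nu$ invertible in $k$. Let $L$ be the \'etale algebra corresponding to the Galois set of its faithful characters; it has dimension $\varphi(\nu)$. Then $M$ acts on $L$ by multiplication, freely outside $0$. For a multiple $r$ of $\varphi(\nu)$, let $V_r=L^{r/\varphi(\nu)}$. Raising to the $\nu$-th power is an invariant morphism $\theta\colon V_r\to\Aa^r$ which vanishes only at $0$.

For a smooth morphism $t\colon D\to\Aa^r$ we put $D^\theta=D\times_{\Aa^r}V_r$. If $Y$ is a complete intersection, then $(\Sigma_rY)^\theta=V_r\langle\theta^{-1}(0),Y\rangle$. By Lemma~\ref{lemm:type}(ii), the projection to $\Sigma_rY$ induces on $\Sr(Y)\{r\}$ the multiplication by an element of rank $\nu^r$ in $\GW(k)$. By (M3), for any integer $s\geq1$:
\begin{equation}
\label{eq:theta}
\text{if $\nu$ is invertible on $\Sr(Y)[1/s]$, then }\Sr((\Sigma_rY)^\theta)[1/s]\xrightarrow{\sim}\Sr(\Sigma_rY)[1/s].
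\end{equation}

\begin{proposition}
\label{prop:converse}
Let $Y,Y'$ be smooth affine varieties, $r$ a positive multiple of $\varphi(\nu)$, and $s\geq1$. Assume that in $\SH(k)[1/s]$, the integer $\nu$ is invertible on $\Sr(Y')$ and
\[
\Sr(Y)\simeq\Sr(Y')\oplus\Sr(Y')\{r\}[-1].
\]
Then there is a complete intersection $X$ with an $M$-equivariant presentation such that:
\begin{itemize}
\item $\Sr(X)[1/s]=0$;
\item $X^M$ is an iterated vector bundle over $Y$;
\item $M$ acts freely on $X-X^M$, and this variety has a rational point.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma~\ref{lemm:presentation} we may assume that $Y$ and $Y'$ are complete intersections. Let $D=\Sigma_rY'\subset\Aa^N$, of codimension $m$. The equation $\theta(v)=t$ presents $D^\theta$ over $D$. Let $X_0=\Aa^N[D^\theta\to D]$, where $M$ acts on the coordinate $v$ only. By \eqref{eq:theta} and Lemma~\ref{lemm:type}(i), we have $\Sr(X_0)[1/s]=0$.

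The fixed locus $X_0^M$ is $\Aa^N[D_0\to D]$, where $D_0=\{t=0\}$ is the product of $Y'$ with an affine space. The inclusion $Y'\to D$ is homotopic to a constant: moving $t$, with $U=0$, takes it into a fibre of $t$ which is an affine space. Hence by Lemma~\ref{lemm:type}(i),
\[
\Sr(X_0^M)\simeq\big(\Sr(Y')\oplus\Sr(Y')\{r\}[-1]\big)\{m\}.
\]
By compactness, some morphism $\Sr(\Sigma_mY)\to\Sr(X_0^M)$ becomes invertible in $\SH(k)[1/s]$. Take $j$ large with $\varphi(\nu)\mid m+j$, and let $X_1=\Sigma_jX_0$. By Corollary~\ref{cor:naive}(i) there is a morphism
\[
\Sigma_{m+j}Y\to\Sigma_j(X_0^M)=X_1^M
\]
which becomes invertible in $\SH(k)[1/s]$.

Let $C\to\Sigma_{m+j}Y$ be a vector bundle having a presentation over $X_1^M$. Adding a variable $v'\in V_{m+j}$ and the equation $\theta(v')=t$ gives a presentation of $C^\theta$. Put $X=X_1[C^\theta\to X_1^M]$, using the generator $v$ of the ideal of $X_1^M$. Then $\Sr(X)[1/s]=0$, again by \eqref{eq:theta} and Lemma~\ref{lemm:type}(i).

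The ambient representation of $X$ is geometrically a sum of trivial and faithful characters, so the action is free outside $X^M$. The locus $X^M$ is the subvariety $\{t=0\}$ of $C$, an iterated vector bundle over $Y$. Finally, $X_0$ has rational points with $v\neq0$ above $\Aa^N-D$. They give points of $X_1-X_1^M$, which lift to $X$.
\end{proof}

\begin{lemma}
\label{lemm:relation}
Let $a,b$ be distinct primes. Assume that $k$ has Galois extensions with groups $(\Zz/a)^2$ and $(\Zz/b)^2$. Then there are finite \'etale schemes $A,B$ without rational point such that, in $\SH(k)[1/ab]$, the morphism $\Sp(A)\to\un$ has a section and $\Sr(A)\simeq\Sp(B)$.
\end{lemma}
\begin{proof}
We invert $ab$. Let $B_a$ be the spectrum of the first extension, and $\Gamma$ a subgroup of $(\Zz/a)^2$. One composite of the projection $\Sp(B_a)\to\Sp(B_a/\Gamma)$ with the transfer is $\sum_{\gamma\in\Gamma}\gamma$. The other is the multiplication by a form of rank $|\Gamma|$, which is invertible by (M3). Thus $\Sp(B_a/\Gamma)$ is the summand of $\Gamma$-invariants of $\Sp(B_a)$, and in particular it splits as $\un\oplus\Sr(B_a/\Gamma)$. The idempotents of the group ring now give
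\[
\Sr(B_a)\simeq\bigoplus_\Gamma\Sr(B_a/\Gamma),
\]
where $\Gamma$ runs over the $a+1$ subgroups of order $a$. Let $A_a$ be the disjoint union of these $B_a/\Gamma$, and define $A_b,B_b$ likewise. Choose positive integers $x,y$ with $xa-yb=1$. Let $A$ consist of $x$ copies of $A_a$ and $y$ copies of $B_b$, and let $B$ consist of $x$ copies of $B_a$ and $y$ copies of $A_b$. The sum of the reduced spectra of the points is the same for $A$ and $B$, and $A$ has exactly one more point than $B$.
\end{proof}

\subsection{A criterion}
\begin{theorem}
\label{th:criterion}
Let $\Xi$ be as in Proposition~\ref{prop:torus}, and $a,b,A,B$ as in Lemma~\ref{lemm:relation}. Let $Z$ be a smooth affine variety such that $lab$ is invertible on $\Sr(Z)$. If there is a morphism $\Xi\sqcup A\sqcup B\to Z$, then $G$ acts on an affine space in such a way that the fixed locus admits a morphism to $Z$.
\end{theorem}
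\begin{proof}
We may assume that $Z$ is a complete intersection. Let $N=\Sr(Z)$ and $e=\dim Z+1$.

Let $W\subset\Aa^n$ be a complete intersection of codimension $m$ with a rational point. By Lemma~\ref{lemm:presentation} some constant morphism $\Aa^j\to W$ has a presentation, and $\Sr(\Aa^n[\Aa^j\to W])\simeq\Sr(W)\{m\}[-1]$ by Lemma~\ref{lemm:type}(i). We apply this once or twice starting from $\Sigma_1Z$, and then suspend. For a large multiple $r$ of $l-1$ we obtain complete intersections $W_1,W_2$ with
\[
\Sr(W_1)\simeq N\{r-e\}[-1],\qquad\Sr(W_2)\simeq N\{2r-e\}[-2].
\]

Let $Z_1=Z\times\Aa^1$. Since $k$ is infinite, the morphism $A\sqcup B\to Z$ lifts to a closed immersion in $Z_1$ avoiding $Z\times0$. Put
\[
Y'=Z_1\langle B,W_1\rangle,\qquad Y=Z_1\langle A,W_1\rangle\times_{Z_1}Z_1\langle B,W_2\rangle.
\]
Both are affine bundles above $Z\times0$, so their projections to $Z$ have sections. By purity and Lemma~\ref{lemm:type}(ii), used twice in the case of $Y$,
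\begin{align*}
\Sr(Y')&\simeq N\oplus\big(\Sp(B)\wedge N\big)\{r\}[-1],\\
\Sr(Y)&\simeq N\oplus\big(\Sp(A)\wedge N\big)\{r\}[-1]\oplus\big(\Sp(B)\wedge N\big)\{2r\}[-2].
\end{align*}
As $ab$ is invertible on $N$, we have $\Sp(A)\wedge N\simeq N\oplus(\Sp(B)\wedge N)$. Therefore $\Sr(Y)\simeq\Sr(Y')\oplus\Sr(Y')\{r\}[-1]$.

Proposition~\ref{prop:converse}, with $M=G$ and $s=1$, yields a contractible $X$ together with morphisms $\Xi\to Z\to X^G\to Z$. We conclude by Proposition~\ref{prop:torus}.
\end{proof}

\section{Acyclic varieties without rational points}
\label{sect:fields}

\subsection{The varieties}
Let $\Phi$ be a non-empty finite \'etale $k$-scheme without rational point. Using primitive elements, we find a monic separable polynomial $Q$ without root in $k$, and a morphism $\Phi\to\{Q=0\}$. If $k$ is henselian for a discrete valuation $v$, then $Q$ has no root in the completion, so $v(Q(y))$ is bounded above for $y\in k$. We denote by $\pi$ a uniformiser.

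\begin{proposition}
\label{prop:char0}
Let $k$ be a henselian discretely valued field of characteristic zero and finite $2$-cohomological dimension, with residue field $\kappa$. Let $a,b$ be distinct primes such that $\kappa$ contains a root of unity of order $ab$, and $\kappa^\times$ is neither $a$-divisible nor $b$-divisible. Then there is a smooth affine variety $Z$ with $Z(k)=\varnothing$, admitting a morphism $\Phi\to Z$, such that every integer prime to $ab$ is invertible on $\Sr(Z)$.
\end{proposition}
\begin{proof}
The field $k$ contains a root of unity of order $ab>2$, hence is not formally real. By Kummer theory Lemma~\ref{lemm:relation} applies. We enlarge $\Phi$ so that it contains $A\sqcup B$.

Let $M$ be the twist of $\mu_{a^2}$ by a non-trivial unramified character with values in $1+a\Zz/a^2\Zz$. The $a$-th power is a surjection $M\to\mu_a$, and $M$ becomes constant over an extension $k'/k$ of degree dividing $a$. Choose distinct small non-zero elements $\epsilon_i\in k$ such that
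\[
P=\pi\,Q\,(Q+\epsilon_1)\cdots(Q+\epsilon_{a-1})
\]
is separable and satisfies $v(P(y))\equiv1\bmod a$ for all $y\in k$ (compare the conic bundles of \cite{CTC}). The group $M$ acts through $\mu_a$ on the smooth curve $W=\{w^a=P(y)\}$, with quotient $\Aa^1$. There is a morphism $\Phi\to W$.\\

Let $r=\varphi(a^2)$, and let $J$ be an affine variety which is an affine bundle over the complement of two rational points in $\Aa^r$. Then $\Sp(J)\simeq\un\oplus\un\{r\}[-1]^{\oplus2}$. Put $Y=A\sqcup(B\times J)$ and $Y'=\Spec k\sqcup B\sqcup B$. After inverting $ab$,
\[
\Sr(Y)\simeq\Sp(B)\oplus\Sp(B\times J)\simeq\Sr(Y')\oplus\Sr(Y')\{r\}[-1].
\]
Let $X$ be the $M$-variety given by Proposition~\ref{prop:converse} with $s=ab$. The composite $\sigma\colon X^M\to Y\to A\sqcup B\to W$ gives an equivariant morphism
\[
M\times X^M\to W\times X^M,\qquad(g,x)\mapsto(g\sigma(x),x).
\]
Let $C\to M\times X^M$ be a vector bundle as in Lemma~\ref{lemm:presentation}, and put
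\[
Z'=(W\times X)[C\to W\times X^M].
\]
The group $M$ acts freely on $Z'$, so $Z=Z'/M$ is smooth and affine. A rational point of $X-X^M$ gives a morphism $\Phi\to W\times(X-X^M)$, which lifts to $Z'$.\\

Assume that $Z$ has a rational point. Its fibre in $Z'$ is an $M$-torsor mapping equivariantly to $W$. So its class $\xi\in H^1(k,M)$ maps to the class of $P(y)$ in $H^1(k,\mu_a)$, for some $y\in k$. The restriction of $\xi$ to the inertia group is a Galois-equivariant homomorphism to $M$, which factors through the tame quotient $\mu_{a^2}$. Its composite with $M\to\mu_a$ is surjective, because $v(P(y))$ is prime to $a$. Hence $\mu_{a^2}\simeq M$, contradicting the choice of $M$.\\

It remains to study $\Sr(Z)$. We compute the motive $\Mo(Z)$ with coefficients in $\Lambda=\Zz[1/ab]$. Extension of scalars to $k'$ is conservative on such motives, so we may assume that $M$ is constant. For a finite group of order invertible in $\Lambda$, the motive of a smooth quotient is the invariant summand. In particular $\Mo(W)^M=\Lambda$. It follows that
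\[
\Mo(C)^M=\Mo(X^M)\to\Mo(W\times X^M)^M
\]
is an isomorphism. The morphism $Z'\to W\times X$ is transverse to $W\times X^M$, and is an affine bundle over the complement. Taking invariants in the Gysin triangles, we obtain
\[
\Mo(Z)=\Mo(Z')^M\simeq\Mo(W\times X)^M\simeq\Mo(W)^M=\Lambda.
\]
So if $n$ is prime to $ab$, the cone of the multiplication by $n$ on $\Sr(Z)$ has vanishing motive. It is zero by (M4).
\end{proof}

In positive characteristic we use forms of the affine line.

\begin{proposition}
\label{prop:charp}
Assume that $\carac k=p>0$, and that $k$ is either a henselian discretely valued field, or the function field of a curve over an algebraically closed field. Then there is a smooth affine curve $Z$ with $Z(k)=\varnothing$, admitting a morphism $\Phi\to Z$, such that every integer prime to $p$ is invertible on $\Sr(Z)$.
\end{proposition}
\begin{proof}
The \'etale algebra $k[y]/Q$ is generated by $y^p$. So $Q$ divides a polynomial $f_0=y-\eta(y^p)$ with $\deg\eta<\deg Q$. For $u\in k$, the polynomial $f=f_0+uQ^p$ is divisible by $Q$ and has derivative $1$.

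In the henselian case, $v(f_0(y)/Q(y)^p)$ is bounded below for $y\in k$. Take $u=\pi^{-n}$, with $n$ large and prime to $p$. Then $v(f(y))\equiv-n\bmod p$ for all $y\in k$, and $Z=\{w^p=f(y)\}$ has no rational point.

In the function field case, take $u\notin k^p$ and let $\delta=d/du$. Let $h(y)$ be the degree of the divisor of poles of $y\in k$. Then $h(\delta y)\leq2h(y)+O(1)$, and $h(g(y))=\deg g\cdot h(y)+O(1)$ for a fixed non-zero polynomial $g$. If $f(y)\in k^p$, then $\delta y=-f^\delta(y)$, where $f^\delta$ is obtained by applying $\delta$ to the coefficients of $f$. This polynomial has degree $p\deg Q\geq4$, so $h(y)$ is bounded. Hence there is a power $p^n>1$ exceeding $h(f(y))$ for all such $y$. Let
\[
Z=\{w^{p^n}=f(y),\quad z^p=w+uQ(y)^p\}\subset\Aa^3.
\]
At a rational point we would have $h(w)=0$, hence $\delta w=0$. Applying $\delta$ to the second equation would give $Q(y)=0$, which is impossible.

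In both cases $Z$ is smooth by the Jacobian criterion, and contains $\{Q=0\}$. It is finite and radicial over the $y$-line, hence becomes an affine line over the perfect closure of $k$. By (M5) we have $\Sr(Z)[1/p]=0$, and by compactness $\Sr(Z)$ is killed by a power of $p$.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{th:2}]
It suffices to treat $G=\Zz/l$. Indeed, if $G$ acts on an affine space $P$ and is contained in a finite group $G'$, then the variety of $G$-equivariant maps $G'\to P$ is an affine space on which $G'$ acts with fixed locus $P^G$.

We may replace $k$ by any algebraic extension. For an action without rational fixed point over such an extension is defined over a finite subextension $k'/k$, and its Weil restriction from $k'$ to $k$ has no rational fixed point.

We claim that, after such a replacement, the field $k$ has the following properties.
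\begin{enumerate}[(a)]
\item There is a torus $T$ such that $T(k)$ has no $l$-torsion and is not $l$-divisible.
\item Either $k$ is the function field of a curve over an algebraically closed field of positive characteristic, and we put $\kappa=k$; or $k$ is a henselian discretely valued field of finite cohomological dimension, with residue field $\kappa$.
\item There are distinct primes $a_1,\dots,a_4$, different from $l$, such that for each $i$ the field $\kappa$ contains a root of unity of order $a_i$ and $\kappa^\times$ is not $a_i$-divisible.
\end{enumerate}
For (a) we will use the torus $T_L=R_{L/k}\Gm/\Gm$, where $L/k$ is separable of degree prime to $l$. If $k$ contains the $l$-th roots of unity, then $T_L(k)=L^\times/k^\times$ has no $l$-torsion, by Kummer theory.\\

(i): We pass to the henselisation, and then to its unramified extension of degree $f=f_1f_2f_3f_4$, where the $f_i$ are distinct primes larger than $l$. Since $f$ is prime to $l-1$, we still have $l\nmid q^f-1$. The integers $(q^{f_i}-1)/(q-1)$ are pairwise coprime, and we take for $a_i$ a prime factor of the $i$-th one. This gives (b) and (c).

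If $k$ has no root of unity of order $l$, then (a) holds with $T=\Gm$. Otherwise the residue characteristic must be $l$. Let $L/k$ be unramified of degree $l+1$. Then $T_L(k)$ surjects onto the finite group $(\Oc_L/\pi^2)^\times/(\Oc_k/\pi^2)^\times$, whose order is divisible by $l$. So $T_L(k)$ is not $l$-divisible.

(ii): Enlarging the subfield and passing to its algebraic closure, we may assume that $k$ is the function field of a curve over an algebraically closed field. Then (b) and (c) are clear. Let $L/k$ be cyclic of degree $a_1$, and let $w\neq w'$ be two places of $L$ above the same place of $k$. Then $w-w'$ maps $T_L(k)$ onto $\Zz$, whence (a).

(iii): By (ii) we may assume that $\carac k=0$. We may also assume that $k$ is the function field of a surface over an algebraically closed field. We henselise at a divisorial valuation, so that $\kappa$ is the function field of a curve. Then (b) and (c) hold. Choose an extension of $\kappa$ as in (ii), and let $L/k$ be its unramified lift. Reduction of units followed by $w-w'$ maps $T_L(k)$ onto $\Zz$. This proves the claim.\\

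By (b) and (c), the field $k$ is infinite, not formally real, and has a Galois extension with group $(\Zz/a_i)^2$ for each $i$. Let $A,B$ be given by Lemma~\ref{lemm:relation} for the primes $a_3,a_4$. Choose $c\in T(k)$ which is not an $l$-th power. Then $\Phi=\Xi\sqcup A\sqcup B$ has no rational point. We apply Proposition~\ref{prop:char0} with the primes $a_1,a_2$ in characteristic zero, and Proposition~\ref{prop:charp} in positive characteristic. We obtain a smooth affine variety $Z$ with $Z(k)=\varnothing$ and a morphism $\Phi\to Z$, such that $la_3a_4$ is invertible on $\Sr(Z)$. The action provided by Theorem~\ref{th:criterion} has no rational fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Statement (i) follows from Theorem~\ref{th:2}(i) and \cite{EN}. In (ii), finite fields have the fixed point property by \cite{Ser}. An infinite finitely generated field of positive characteristic satisfies condition (ii) of Theorem~\ref{th:2}. A finitely generated field of characteristic zero embeds in a finite extension of $\Qq_l$. The induced valuation is discrete, with finite residue field of characteristic $l$, so condition (i) of Theorem~\ref{th:2} holds.
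\end{proof}

\end{document}
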